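# JORDAN s-IDENTITIES IN FINITELY MANY VARIABLES

Claude

*Autonomous unpublished manuscript*

## INTRODUCTION

Throughout, $F$ is a field of characteristic 0 and $X_n=\{x_1,\dots,x_n\}$. We write $J[X_n]$ for the free Jordan algebra, $As[X_n]$ for the free associative algebra with unit, and $\pi$ for the natural map from the first to the second. The image of $\pi$ is the free special Jordan algebra $SJ[X_n]$, and its kernel $S_n$ consists of the *s-identities*. By $T(f,g,\dots)$ we mean the ideal generated by all values of $f,g,\dots$ in the algebra under discussion.

Shirshov's theorem gives $S_2=0$, while $S_3\ne0$ by Albert and Paige [3]. Glennie [4] found an s-identity $G_8$ of degree 8, and Sverchkov [5] proved that $S_3=T(G_8)$. His proof rests on a basis of $SJ[X_3]$, and he points out that no constructive basis is available for four generators. Recent work on more variables proceeds degree by degree [6, 7]. We know of no earlier proof that even $S_4$ is finitely based. The theorem of Vais and Zelmanov [8] does not apply directly, since $SJ[X_n]$ is not a PI-algebra for $n\ge2$.

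Here we remove the restriction on the number of variables. For every $n$ we prove the following (Theorems 2 and 3).

* All s-identities in $n$ variables follow from $G_8$ and finitely many others. In fact, $J[X_n]$ satisfies the ascending chain condition on T-ideals.
* The identity $G_8$ alone implies every s-identity lying in $T(p^2)$, for a polynomial $p$ of explicit form whose square does not vanish even on symmetric $3\times3$ matrices. Moreover, $S_n/T(G_8)$ is nilpotent.
* The ideal $S_n$ has polynomial growth.

We do not decide whether $G_8$ alone generates $S_n$ for $n\ge4$, and we do not exhibit the additional identities. For $n=3$, the basis found in [5] remains the sharper statement.

Several ideas are borrowed. The polynomials of Lemma 6 are modelled on Zelmanov's tetrad eaters [11], and Proposition 1 is related to Jacobson's coordinatization theorem. Flips of coloured triangulations were studied by Gravier and Payan [12], and hexagon moves for three colours in [13, 14]. The first half of Lemma 5 is a length reduction of the kind used by Zelmanov and Skosyrskii; its second half adapts the flat extension argument of [15]. Medvedev [10] studied radicals of $J[X_n]$. We could not consult that paper, and so claim no priority for the intermediate equality $S_n\cap T(q_N^2)=0$ in Theorem 2.

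Standard notation and facts are taken from [1, 2]. A Jordan algebra is *PI* if it satisfies an identity that is not an s-identity. We use the following results.

**(A)** (Shirshov, Macdonald, Cohn; see [1].) An s-identity in three variables that has degree at most 1 in one of them is zero. The elements of $As[X_3]$ without constant term that are fixed by the reversal $*$ lie in $SJ[X_3]$.

**(B)** (Sverchkov [5].) $S_3=T(G_8)$. We need two consequences for the variety $\mathcal G$ defined by $G_8$. First, $\mathcal G$ is closed under adjoining a unit. Second, if $D(x,y;z)$ is a Jordan polynomial linear in $z$ with $\pi D=[[x,y]^3,z]$, then $z\mapsto D(x,y;z)$ is a derivation of every algebra in $\mathcal G$. This is Shestakov's form of $G_8$.

**(C)** (Vais, Zelmanov [8].) The subvarieties of the variety generated by a finitely generated Jordan PI-algebra over $F$ satisfy the descending chain condition.

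**(D)** (Medvedev [9].) A finitely generated Jordan PI-algebra over $F$ has a nilpotent upper nil radical, and its universal multiplicative envelope is PI.

**(E)** (Zelmanov [11].) A prime Jordan algebra without nonzero nil ideals is special or is an Albert ring. Albert rings do not satisfy $G_8$ [4].

## 1. TRIANGULATIONS AND PEIRCE PRODUCTS

Put $a\circ b=2a\cdot b$. Let $e$ be an idempotent of a unital Jordan algebra $B$, with Peirce projections $P_1,P_{1/2},P_0$. For $u,u'\in B_1(e)$, $v\in B_0(e)$ and $a,b\in B_{1/2}(e)$, the standard Peirce identities read

$$(u\circ u')\circ a=u\circ(u'\circ a)+u'\circ(u\circ a),\tag{1}$$

$$(u\circ a)\circ v=u\circ(a\circ v),\tag{2}$$

$$P_1((a\circ v)\circ b)=P_1(a\circ(v\circ b)),\tag{3}$$

$$v\circ P_0(a\circ b)=P_0((v\circ a)\circ b+a\circ(v\circ b)).\tag{4}$$

Now let $1=\sum e_i$ be a finite sum of orthogonal idempotents, with Peirce spaces $B_{ij}=B_{ji}$ and projections $P_{ij}$. The indices are called *colours*.

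A *chain* $w=(a_1,\dots,a_m)$ is a sequence of colours $i_0,\dots,i_m$ together with *letters* $a_s\in B_{i_{s-1}i_s}$. The reversed chain is $w^*$. We picture $w$ as a convex polygon with vertices $0,\dots,m$, where vertex $s$ has colour $i_s$ and the side from $s-1$ to $s$ carries $a_s$. The remaining side is the *base*.

Triangulations of the polygon correspond to bracketings of $a_1\circ\dots\circ a_m$. A triangulation is *proper* if every diagonal joins vertices of different colours. Its *value* is $P_{i_0i_m}$ applied to the bracketed product. In a proper triangulation, the bracket belonging to a diagonal from $s$ to $t$ lies in $B_{i_si_t}$.

**Definition.** A chain $w$ is *regular* if it has a proper triangulation and all its proper triangulations have the same value. This value is denoted by $\langle w\rangle$.

Clearly $\langle w^*\rangle=\langle w\rangle$. Call a vertex *removable* if its two neighbours have different colours. An *ear* at a vertex is the triangle formed by it and its neighbours.

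**LEMMA 1.** Let a polygon have at least three colours, and let both ends of a given side have colours in $\{i,j\}$. Then there is a proper triangulation in which the triangle on this side has its third vertex coloured outside $\{i,j\}$.

**Proof.** We induct on the number of vertices. Number them $v_0,\dots,v_m$ so that the given side is $v_0v_1$. If a colour outside $\{i,j\}$ occurs exactly once, take the fan of all diagonals from its vertex.

Otherwise $m\ge3$. The colours of $v_1,\dots,v_m,v_0$ do not alternate between two values, so some $v_s$ with $2\le s\le m$ is removable. Suppose its colour occurs only once. Then a neighbour $v'$ of $v_s$ among $v_2,\dots,v_m$ is also removable. The colour of $v'$ is repeated, since otherwise $v_0,v_s,v'$ would have three different colours in $\{i,j\}$.

Thus one of $v_2,\dots,v_m$ is removable and has a repeated colour. Cut off the ear there and apply the inductive hypothesis. ∎

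**LEMMA 2.** A chain in which some colour occurs exactly once is regular.

**Proof.** First we show that a flip between proper triangulations preserves the value. Let the quadrilateral of the flip have colours $i,j,k,l$ in order, so that $i\ne k$ and $j\ne l$. We need

$$P_{il}((a\circ b)\circ c)=P_{il}(a\circ(b\circ c)),\qquad a\in B_{ij},\ b\in B_{jk},\ c\in B_{kl}.$$

If $\{i,j\}\cap\{k,l\}=\varnothing$, this is (2) for $e=\sum_{s\in\{i,j\}}e_s$. Otherwise $i=l$ or $j=k$. In either case $\{i,l\}\cap\{j,k\}=\varnothing$, and the equality is (3) for $e=\sum_{s\in\{i,l\}}e_s$.

Let $v$ be the only vertex of its colour. The fan at $v$ is proper. Any other proper triangulation has a triangle at $v$ whose opposite side is a diagonal. Flipping that diagonal preserves properness and adds a diagonal at $v$. Hence every proper triangulation can be flipped to the fan. ∎

Let $\mathcal V$ be either the variety of all Jordan algebras or $\mathcal G$. Let $\mathcal J$ be the unital algebra of $\mathcal V$ freely generated by orthogonal idempotents $e_i$ with sum 1 and by elements $z$, each prescribed to lie in some $\mathcal J_{ij}$. We say that $z$ *carries* the colours $i,j$.

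Let $\mathcal A$ be the path algebra on the set of colours with the following arrows: a pair of opposite arrows $\hat z,\hat z^*$ for each $z\in\mathcal J_{ij}$ with $i\neq j$, and one loop $\hat z=\hat z^*$ for each $z\in\mathcal J_{ii}$. Reversal of paths is an involution of $\mathcal A$. There is a homomorphism $\pi:\mathcal J\to\mathcal A^{(+)}$ fixing the $e_i$ and sending $z$ to $\hat z+\hat z^*$ or to $\hat z$, respectively. Both algebras are graded by the multidegree $\nu$ in the generators $z$.

A chain $w$ of generators is the same thing as a path $\hat w$. If $w$ is regular and has at least two colours, then multiplying out gives

$$\pi\langle w\rangle=\hat w+\hat w^*.\tag{5}$$

**LEMMA 3.** Let the generators occurring in a multidegree $\nu$ carry a set $\Lambda$ of at least three colours. Suppose that every chain in $\mathcal J$ that has at most $|\nu|$ letters and contains all colours of $\Lambda$ is regular. Then $\pi$ maps $\mathcal J_\nu$ isomorphically onto the symmetric part of $\mathcal A_\nu$. The hypothesis on chains always holds if $|\nu|\le4$.

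**Proof.** The last assertion follows from Lemma 2, since five vertices cannot use three colours twice each. By (5), it suffices to show that $\mathcal J_\nu$ is spanned by the values of chains of generators.

We begin with a splitting operation. Suppose that a properly triangulated chain has a letter

$$a=P_{st}(a'\circ a''),\qquad a'\in\mathcal J_{sl},\ a''\in\mathcal J_{lt}.\tag{6}$$

If $s\ne t$, we attach a triangle to this side. This replaces $a$ by $a',a''$ and preserves both properness and the value.

Suppose $s=t$ and the triangle on this side has a third vertex of colour $k\notin\{s,l\}$. That triangle forms a product $a\circ c$ with $c\in\mathcal J_{sk}$. By (1) for $e=\sum_{r\in\{s,l\}}e_r$,

$$a\circ c=a'\circ(a''\circ c)+a''\circ(a'\circ c).$$

So the value is a sum of two values of properly triangulated chains, in which $a$ is replaced by $a',a''$ or by $a'',a'$. In both cases the new vertex has colour $l$.

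Now take $f\in\mathcal J_\nu\cap\mathcal J_{ij}$ and regard it as a chain with one letter. We expand it in two stages, keeping all letters homogeneous of positive degree.

*First stage.* Suppose a colour $l\in\Lambda$ is missing from the vertices. Some letter $a\in\mathcal J_{st}$ has positive degree in a generator carrying $l$. By (4), the space

$$\mathcal J_1(e_l)+\mathcal J_{1/2}(e_l)+P_0\big(\mathcal J_{1/2}(e_l)\circ\mathcal J_{1/2}(e_l)\big)$$

is an ideal. It contains that generator, and hence contains $a$. Since $s,t\ne l$, the letter $a$ is a sum of elements (6).

If $a$ is the only letter, these elements are values of chains with two letters and at least two colours. If there are more letters and $s=t$, the third vertex over $a$ does not have colour $s$: otherwise none of the three sides of that triangle could be a diagonal, and the polygon would be monochromatic. It does not have colour $l$ either. So splitting applies. After finitely many steps, every chain contains all colours of $\Lambda$.

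*Second stage.* The chains are now regular. A letter of degree 1 is a multiple of a generator. A letter of higher degree is a sum of elements (6), for various $l$, with $a',a''$ of positive degree. If $s=t$, Lemma 1 provides a triangulation to which splitting applies, and regularity allows us to use it. Each step increases the number of letters, so the process ends with chains of generators. ∎

**LEMMA 4.** Every chain with at least four colours is regular. If $B\in\mathcal G$, three colours suffice.

**Proof.** Proper triangulations exist by Lemma 1. We prove equality of their values by induction on the length. By Lemma 2, we may assume that each colour occurs at least twice, so there are at least six vertices.

Cutting off the ear at a removable vertex $v$ leaves a shorter chain with the same colours. By induction, all proper triangulations with an ear at $v$ have one value $\varphi(v)$. This includes the case where $v$ is an end of the base: the value is then computed from the value of the shorter chain and the remaining letter.

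Every triangulation has ears at two nonadjacent vertices. Given two triangulations, some ear vertex of the first is equal or nonadjacent to some ear vertex of the second, since the polygon is not a quadrilateral. It therefore suffices to prove $\varphi(v)=\varphi(w)$ for nonadjacent removable vertices $v,w$.

If at least three colours remain after deleting $v$ and $w$, Lemma 1 gives a proper triangulation with both ears, and $\varphi(v)=\varphi(w)$. This settles the case of four or more colours.

Now suppose there are exactly three colours. Call two vertices *twins* if they are the only vertices of their colour. We have shown that $\varphi$ agrees on nonadjacent removable vertices that are not twins. So let $v,w$ be twins, joined by the arcs

$$w,u_1,\dots,u_r,v\quad\text{and}\quad w,t_1,\dots,t_s,v,\qquad r\ge s\ge1,\quad r+s\ge4.$$

The vertices $u_1,u_r$ are removable, with $\varphi(u_1)=\varphi(v)$ and $\varphi(u_r)=\varphi(w)$. The same holds for $t_1,t_s$ when $s\ge2$.

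If $r\ge3$, we are done unless $u_1,u_r$ are twins. In that event all remaining vertices have the third colour. For $r\ge4$, the vertex $u_2$ is removable and $\varphi(v)=\varphi(u_2)=\varphi(w)$. For $r=3$ and $s\ge2$, we have $\varphi(t_1)=\varphi(u_3)$. If $r=2$, then $s=2$, and $\varphi(u_1)=\varphi(t_2)$ unless $u_1,t_2$ are twins.

Only two hexagons remain, with cyclic colour patterns $kjijki$ and $kijkij$. Cut the first along $u_2t_1$ and the second along $vw$. The ends of the cut have the same colour. Each half has two further vertices, which have the other two colours, and on which $\varphi$ takes the values $\varphi(v)$ and $\varphi(w)$.

The half not containing the base is a subchain $t=(a,b,c)$ with colours $1,2,3,1$, after renaming. Up to reversal, the whole chain is $(t,f,g)$ or $(f,t,g)$. The equality $\varphi(v)=\varphi(w)$ becomes, respectively,

$$\langle t,f\circ g\rangle=\langle t,f\rangle\circ g,\qquad f\in B_{1j},\ g\in B_{jk},\tag{7}$$

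$$\langle f,t\rangle\circ g=f\circ\langle t,g\rangle,\qquad f\in B_{j1},\ g\in B_{1k},\tag{8}$$

where $\{j,k\}=\{2,3\}$.

Here we use $G_8$. Treat $a,b,c$ as generators and compute in $\mathcal A$. Put $k_1=\hat t-\hat t^*$, and define $k_2,k_3$ in the same way from $(b,c,a)$ and $(c,a,b)$. Take $x=\sum\alpha_ie_i$ with distinct scalars $\alpha_i$. The part of $[x,a+b+c]^3$ linear in each of $a,b,c$ equals

$$(\alpha_1-\alpha_2)(\alpha_2-\alpha_3)(\alpha_3-\alpha_1)(k_1+k_2+k_3).$$

Also $[a,b\circ c]=k_1-k_2$ and $[c,a\circ b]=k_3-k_1$. Hence a linear combination of the linearized derivation from (B) and the inner derivations $[R_a,R_{b\circ c}]$, $[R_c,R_{a\circ b}]$ is a derivation $\partial$ of $B$ whose associative expansion is $f\mapsto[k_1,f]$.

Put $u=\langle t\rangle\in B_{11}$. Lemma 3 in degree 4 allows us to check the following formulas in $\mathcal A$, where they are immediate:

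$$\partial B_{23}=0,\qquad 2\langle t,f\rangle=u\circ f+\partial f,\qquad 2\langle f,t\rangle=u\circ f-\partial f\qquad(f\in B_{12}\cup B_{13}).$$

Now (7) follows from (2) and $\partial(f\circ g)=\partial f\circ g$. Likewise, (8) follows from (3) and $0=\partial(f\circ g)=\partial f\circ g+f\circ\partial g$. ∎

Lemmas 3 and 4 together give the following.

**PROPOSITION 1.** If the generators occurring in $\nu$ carry at least four colours, then $\pi$ maps $\mathcal J_\nu$ isomorphically onto the symmetric part of $\mathcal A_\nu$. For $\mathcal V=\mathcal G$, three colours suffice.

## 2. s-IDENTITIES AND EIGENVALUES OF A VARIABLE

We now replace the idempotents by the eigenvalues of one variable $x$. Let $C$ be the ring of symmetric polynomials in $\lambda,\mu$. By (A), it acts on any Jordan algebra containing $x$, with $f(\lambda)g(\mu)+g(\lambda)f(\mu)$ acting as $2U_{f(x),g(x)}$. In particular, $f(\lambda)+f(\mu)$ acts as $2R_{f(x)}$. In an associative algebra, $\lambda^i\mu^j$ corresponds to $y\mapsto x^iyx^j$.

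The ring $C_d=C^{\otimes d}$ acts on polynomials linear in $y_1,\dots,y_d$. An element $c$ of the $s$th factor acts by the substitution $y_s\mapsto y_sc$. Write $\lambda_s,\mu_s$ for the variables of that factor, and put

$$\chi_s(t)=(t-\lambda_s)(t-\mu_s),\qquad \delta_4=\operatorname{disc}(\chi_1\chi_2),$$

$$\delta_3=(\lambda_1-\mu_1)^2(\lambda_2-\mu_2)^2(\lambda_1+\mu_1-\lambda_2-\mu_2).$$

If $\delta_r$ is nonzero at a point, then $\lambda_1,\mu_1,\lambda_2,\mu_2$ take at least $r$ different values there.

From now on we treat two cases together.

* **Case I.** $\mathcal V$ is the variety of all Jordan algebras, and $\delta=\delta_4$.
* **Case II.** $\mathcal V=\mathcal G$ and $\delta=\delta_3$.

For $d\ge2$, let $M_d$ be the space of elements linear in each $y_s$ in the free algebra of $\mathcal V$ on $x,y_1,\dots,y_d$. Let $A_d$ be the corresponding space of associative polynomials, and $H_d$ its symmetric part.

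**THEOREM 1.** The kernel and the cokernel of $\pi:M_d\to H_d$ are annihilated by a power of $\delta$.

**Proof.** We may assume that $F$ is algebraically closed. Fix a maximal ideal $\mathfrak m$ of $C_d$ with $\delta\notin\mathfrak m$. It assigns to each $s$ an unordered pair of scalars $\{\alpha_s,\beta_s\}$. The set $\Lambda$ of all these scalars has at least four elements in Case I and at least three in Case II.

Fix $k\ge1$ and put

$$\chi=\chi_1\cdots\chi_d,\qquad h(t)=\prod_{\alpha\in\Lambda}(t-\alpha)^{2dk}.$$

Then $\chi$ divides $h$ modulo $\mathfrak m^k$. We claim that $A_d$ and $M_d$ are finitely generated $C_d$-modules, and that

$$A_d\cap(h(x))\subseteq\mathfrak m^kA_d,\qquad M_d\cap(h(x))\subseteq\mathfrak m^kM_d.\tag{9}$$

Here $(h(x))$ is the ideal generated in the relevant free algebra with unit.

The space $A_d$ is a direct sum, over the orderings of the $y_s$, of rings $F[\xi_0,\dots,\xi_d]$. The variable $\xi_i$ records the power of $x$ in the $i$th gap. Each $\xi_i$ is a root of $\chi$, which proves the claim for $A_d$.

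A monomial in $M_d$ is described by a rooted binary tree $\tau$ with leaves $y_1,\dots,y_d$ and an operator from $C$ on each edge, including the root edge. So $M_d$ is a finite sum of images of $C_d$-linear maps $C^{\otimes E(\tau)}\to M_d$. Let $\chi_e$ be the quadratic polynomial belonging to the edge $e$.

Consider a node with incoming edges $e',e''$ and outgoing edge $e$. The coefficients of the remainder of $\chi_{e'}\chi_{e''}$ modulo $\chi_e$ annihilate the product $y\cdot y'$ formed at this node. By (A), it is enough to check this on the associative words $yy'$ and $y'y$. On each of them it holds because $(t-\xi_0)(t-\xi_2)$ divides $(t-\xi_0)(t-\xi_1)^2(t-\xi_2)$.

The map for $\tau$ therefore factors through the quotient $C_\tau$ of $C^{\otimes E(\tau)}$ by all these coefficients. Induction from the leaves shows that every $\chi_e$ divides $\chi$ in $C_\tau[t]$. The coefficients of a monic divisor of $\chi$ are integral over $C_d$. Hence $C_\tau$ is finite over $C_d$, and $M_d$ is finitely generated.

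If $f$ is a multiple of $h$, then $\chi_e$ divides $f$ modulo $\mathfrak m^k$. Thus $f(\lambda_e)+f(\mu_e)\in\mathfrak m^kC_\tau$. The space $M_d\cap(h(x))$ is spanned by trees in which some edge carries a factor $R_{f(x)}$ of this kind. This proves (9).

Modulo $(h(x))$, there are orthogonal idempotents $e_\alpha=\phi_\alpha(x)$, $\alpha\in\Lambda$, with sum 1. Here $\phi_\alpha$ is a polynomial equal to 1 at $\alpha$ and to 0 at the other points of $\Lambda$. Put

$$\varepsilon_s=\phi_{\alpha_s}(\lambda_s)\phi_{\beta_s}(\mu_s)+\phi_{\beta_s}(\lambda_s)\phi_{\alpha_s}(\mu_s),\qquad \varepsilon=\varepsilon_1\cdots\varepsilon_d.$$

Then $\varepsilon\notin\mathfrak m$, and $y_s\varepsilon_s$ lies in the Peirce space with indices $\alpha_s,\beta_s$.

Take the algebra $\mathcal J$ of Section 1 with colours $\Lambda$ and generators $x_\alpha\in\mathcal J_{\alpha\alpha}$ and $y_s\in\mathcal J_{\alpha_s\beta_s}$. The assignments $x_\alpha\mapsto xe_\alpha$ and $y_s\mapsto y_s\varepsilon_s$ define compatible homomorphisms from $\mathcal J$ and $\mathcal A$ to the free Jordan and associative algebras modulo $(h(x))$. For $g$ in $M_d$ or $A_d$, they send

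$$g'=g\Big(\sum_\alpha x_\alpha,\,y_1,\dots,y_d\Big)$$

to $\varepsilon g$. Every homogeneous component of $g'$ involves all the $y_s$, so Proposition 1 applies to it.

If $g\in M_d$ and $\pi g=0$, then $g'=0$, and (9) gives $\varepsilon g\in\mathfrak m^kM_d$. If $g\in H_d$, then $g'$ is the image of an element of $\mathcal J$ linear in each $y_s$, and (9) gives $\varepsilon g\in\pi M_d+\mathfrak m^kA_d$.

The element $\varepsilon$ is invertible modulo $\mathfrak m^k$, and $k$ is arbitrary. Krull's intersection theorem, applied to $M_d$ and $A_d/\pi M_d$, shows that the kernel and the cokernel vanish after localization at $\mathfrak m$. Both are finitely generated, so the Nullstellensatz completes the proof. ∎

## 3. AUXILIARY RESULTS

The exponent in Theorem 1 depends on $d$. The next lemma will let us manage with boundedly many values of $d$ once the number of generators is fixed.

Let $J$ be the free algebra of $\mathcal V$ on $X_n$, and put $A=As[X_n]$. Let $\mathcal T$ be the tensor algebra of the vector space $J$, and $\mathcal T_k$ the span of tensors of length at most $k$. Put

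$$\rho(a,b)=a\otimes b+b\otimes a-a\circ b.$$

Let $\mathcal R_k$ be the span of the elements $u\,\rho(a,b)\,v$, where $u,v$ are pure tensors of total length at most $k-2$, and let $\mathcal R=\bigcup_k\mathcal R_k$. The map $\pi$ induces an isomorphism $\mathcal T/\mathcal R\cong A$, whose inverse sends each $x_i$ to its class.

**LEMMA 5.** Let $m\ge n+1$.

(a) For $k>m$, we have $\mathcal T_k\subseteq\mathcal T_m+\mathcal R_{k+1}$. In particular, $\mathcal T_m$ maps onto $A$.

(b) $\mathcal T_m\cap\mathcal R\subseteq\mathcal R_{2m+3}$.

**Proof.** (a) Let $k\ge n+2$, and work modulo $\mathcal T_{k-1}+\mathcal R_{k+1}$. Pure tensors of length $k$ are then skew-symmetric in their factors.

The cyclic sum of $[a,b\otimes c+c\otimes b]$ is zero. Hence the cyclic sum of $[a,b\circ c]$ lies in $\mathcal R_3$, and

$$a\otimes(b\circ c)\otimes u\equiv(c\circ a)\otimes b\otimes u+(a\circ b)\otimes c\otimes u$$

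for $u$ of length $k-2$. Together with skew-symmetry, this lowers the degree of any factor other than the first. So we may assume that the last $k-1>n$ factors belong to $X_n$. Two of them coincide, and the tensor is congruent to zero. Thus $\mathcal T_k\subseteq\mathcal T_{k-1}+\mathcal R_{k+1}$, and (a) follows by iteration.

(b) Put

$$K=\{v\in\mathcal T_{m+2}:\mathcal T_mv\subseteq\mathcal R_{2m+3}\},\qquad E=\mathcal T_{m+2}/K.$$

Since $K\supseteq\mathcal T_{m+2}\cap\mathcal R_{m+3}$, part (a) shows that $\mathcal T_m$ maps onto $E$. If $v\in K\cap\mathcal T_{m+1}$ and $a\in J$, then

$$\mathcal T_m\,av\subseteq(\mathcal T_m+\mathcal R_{m+2})v\subseteq\mathcal R_{2m+3},$$

so $av\in K$. Left multiplication by $a$ is therefore well defined on $E$, using representatives in $\mathcal T_{m+1}$.

For $v\in\mathcal T_m$ we have $\rho(a,b)v\in K$. Hence $E$ is a module over $\mathcal T/\mathcal R$. If $t\in\mathcal T_m\cap\mathcal R$, its class in $E$ is $t\cdot\bar1=0$. Thus $t\in K$, and so $t\in\mathcal R_{2m+3}$. ∎

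Define the Jordan polynomials

$$p_N=\delta_3^N(y_1\cdot y_2),\qquad q_N=\delta_4^N(y_3U_{y_1,y_2}).$$

Neither is an s-identity: $\delta_3$ acts on the word $y_1y_2$, and $\delta_4$ on the word $y_1y_3y_2$, as multiplication by a nonzero polynomial in the $\xi_i$. Their squares are not s-identities either, since a free associative algebra is a domain. In fact, $p_N^2$ is nonzero on symmetric $3\times3$ matrices: take $x$ diagonal with distinct entries, $y_1=e_{12}+e_{21}$ and $y_2=e_{23}+e_{32}$.

Write $Q_N=q_N$ in Case I and $Q_N=p_N$ in Case II. Let $y$ denote the list of variables of $Q_N$, including $x$. For an associative element $w$, put $\{w\}=w+w^*$. On tensors, $*$ reverses the order of the factors.

**LEMMA 6.** Fix $L\ge2$. For all sufficiently large $N$, there are Jordan polynomials

$$\Psi(z_1\cdots z_i\,|\,y\,|\,z_{i+1}\cdots z_{i+j}),\qquad 0\le i,j\le L,$$

linear in each $z_s$, with the following properties. Put $Q=Q_N$ and extend $\Psi$ linearly to tensors on both sides. Then, whenever all tensor arguments have length at most $L$, the relations below hold in $J$:

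(a) $\pi\Psi(u|y|v)=\{\pi(u)\,\pi(Q(y))\,\pi(v)\}$ and $\Psi(1|y|1)=2Q(y)$;

(b) $\Psi(u|y|v)=0$ if $u\in\mathcal R_L$ or $v\in\mathcal R_L$;

(c) $\Psi(u|y|v)=\Psi(v^*|y|u^*)$;

(d) $\Psi(u|y|v)\circ z=\Psi(zu|y|v)+\Psi(u|y|vz)$;

(e) $\Psi(u\,|\,y\,|\,v\,Q(y')\,w)=\Psi(u\,Q(y)\,v\,|\,y'\,|\,w)$.

In (e), $Q(y)$ and $Q(y')$ each count as one tensor factor.

**Proof.** Apply the cokernel statement of Theorem 1 to the finitely many symmetric elements $\{z_1\cdots z_i\,\pi(Q_0)\,z_{i+1}\cdots z_{i+j}\}$. Since $\delta$ acts only on $y_1,y_2$, this gives an exponent $N_0$ and polynomials $\Psi$ satisfying (a) for $Q=Q_{N_0}$.

Conditions (b)–(e) amount to finitely many polynomial identities. By (a), the difference between the two sides of each is an s-identity. These differences are linear in all variables except $x$ and, in (e), the variable $x'$ of the list $y'$. Linearizing in $x'$ and applying the kernel statement of Theorem 1, we find that $\delta^{N_1}$ annihilates all of them in $\mathcal V$ for every sufficiently large $N_1$.

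Replace $\Psi$ by $\delta^{N_1}\Psi$ and $Q$ by $Q_{N_0+N_1}$. Property (a) is preserved. The differences in (b)–(d) are multiplied by $\delta^{N_1}$. Those in (e) are multiplied by $\delta^{N_1}$ and by the corresponding operator for $y'$. All of them now vanish. ∎

## 4. SEPARATION OF s-IDENTITIES

**THEOREM 2.** For every $n$ there is an $N$ such that, in $J[X_n]$,

$$S_n\cap T(q_N^2)=0,\qquad S_n\cap T(p_N^2)\subseteq T(G_8).$$

**Proof.** We show in both cases that $\pi$ is injective on the ideal $T(Q^2)$ of $J$. Put $m=n+1$ and $L=4m+5$. Choose $N$ large enough for Lemma 6 in both cases.

Let $P$ be the vector space having as a basis all lists $b$ of elements of $J$ that can be substituted for $y$. Consider the free $A$-bimodule $\mathcal B=A\otimes P\otimes A$. It has an involution and a bimodule map $\theta:\mathcal B\to A$, given by

$$(a\otimes b\otimes a')^*=a'^*\otimes b\otimes a^*,\qquad \theta(a\otimes b\otimes a')=a\,\pi(Q(b))\,a'.$$

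The map $\theta$ commutes with the involutions, and its image $\mathfrak a$ is an ideal of $A$.

Define a linear map $\Psi:\mathcal B\to J$ by

$$\Psi(a\otimes b\otimes a')=\Psi(u|b|v),$$

where $u,v\in\mathcal T_{2m+1}$ represent $a,a'$. Representatives exist by Lemma 5(a). Two representatives of the same element differ by an element of $\mathcal R_{4m+5}$, by Lemma 5(b). So $\Psi$ is well defined by Lemma 6(b).

Choosing representatives in $\mathcal T_m$ and using the rest of Lemma 6, we obtain, for $\beta,\beta'\in\mathcal B$ and $z\in J$,

$$\pi\Psi(\beta)=\{\theta\beta\},\qquad \Psi(\beta^*)=\Psi(\beta),\tag{10}$$

$$\Psi(\beta)\circ z=\Psi\big(\pi(z)\beta+\beta\pi(z)\big),\tag{11}$$

$$\Psi\big(\beta\,\theta(\beta')\big)=\Psi\big(\theta(\beta)\,\beta'\big).\tag{12}$$

By (11), $I=\Psi(\mathcal B\mathfrak a)$ is an ideal of $J$. Parts (a), (c) and (d) of Lemma 6 give $\Psi(1|b|z)=Q(b)\circ z$. Taking $z=Q(b)$, we see that $T(Q^2)\subseteq I$. It remains to prove that $\pi$ is injective on $I$.

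First we show that

$$\gamma\in\mathcal B\mathfrak a,\quad\theta\gamma=0\quad\Longrightarrow\quad\Psi(\gamma)=0.\tag{13}$$

Left ideals of a free associative algebra are free modules [16]. Let $f_k=\theta(\beta'_k)$ be a basis of $\mathfrak a$ as a left module, and write $\gamma=\sum\beta_kf_k$. From $\sum\theta(\beta_k)f_k=0$ we get $\theta(\beta_k)=0$ for all $k$. By (12),

$$\Psi(\gamma)=\sum_k\Psi\big(\theta(\beta_k)\beta'_k\big)=0,$$

which proves (13).

Now let $\gamma=\sum\beta_i\,\theta(\beta'_i)\in\mathcal B\mathfrak a$ satisfy $\pi\Psi(\gamma)=0$. Put

$$\gamma'=\sum_i\beta_i'^*\,\theta(\beta_i^*)\in\mathcal B\mathfrak a.$$

Then $\theta\gamma'=(\theta\gamma)^*$, and (12) and (10) give $\Psi(\gamma')=\Psi(\gamma^*)=\Psi(\gamma)$. Moreover,

$$\theta(\gamma+\gamma')=\{\theta\gamma\}=\pi\Psi(\gamma)=0.$$

By (13), $2\Psi(\gamma)=\Psi(\gamma+\gamma')=0$, as required. ∎

## 5. BASIC RESULT

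**THEOREM 3.** Let $F$ have characteristic 0, and let $n$ be arbitrary.

(1) The algebra $J[X_n]$ satisfies the ascending chain condition on T-ideals. In particular, there are finitely many $f_1,\dots,f_r\in S_n$ such that

$$S_n=T(G_8,f_1,\dots,f_r).$$

(2) There is a $k$ such that every product of $k$ elements of $S_n$, with any bracketing, is a consequence of $G_8$.

(3) There is a constant $c$ such that the components of degree $d$ satisfy

$$\dim(S_n)_d=O(d^c),\qquad \dim J[X_n]_d=\tfrac12\big(n^d+n^{\lceil d/2\rceil}\big)+O(d^c).$$

**Proof.** Take $N$ from Theorem 2, and put $I=T(q_N^2)$. Then $J[X_n]/I$ is a finitely generated PI-algebra, and $I\cap S_n=0$.

(1) A T-ideal $W$ of $J[X_n]$ is the set of all $n$-variable identities of $J[X_n]/W$. So (C) implies that an ascending chain of T-ideals stabilizes as soon as one of its quotients is PI.

Consider a chain $W_1\subseteq W_2\subseteq\cdots$. If some $W_i$ is not contained in $S_n$, its quotient is PI, and we are done. Otherwise, the chain $W_i+I$ stabilizes, and the modular law gives

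$$(W_i+I)\cap S_n=W_i+(I\cap S_n)=W_i.$$

Hence the original chain stabilizes too.

(2) By Theorem 2, $S_n/T(G_8)$ embeds in the finitely generated PI-algebra

$$B=J[X_n]/T(G_8,p_N^2).$$

The quotient of $B$ by its upper nil radical is a subdirect product of prime algebras without nonzero nil ideals. These satisfy $G_8$, so they are special by (E). The image of $S_n$ therefore lies in the nil radical of $B$, which is nilpotent by (D).

(3) The multiplication algebra of a finitely generated Jordan PI-algebra is finitely generated [1], and it is PI by (D). By Shirshov's height theorem it has polynomial growth, and hence so does the Jordan algebra. Since $S_n$ embeds in $J[X_n]/I$, the first estimate follows.

For the second, take the graded ideal $\mathfrak a$ from the proof of Theorem 2 in Case I. By Lemma 5(a), $A/\mathfrak a$ is spanned by products of at most $n+1$ elements from the image of the PI-algebra $J[X_n]/T(q_N)$. Thus $A/\mathfrak a$ has polynomial growth.

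By (10), $\{a\}\in SJ[X_n]$ for every $a\in\mathfrak a$. Consequently, the codimension of $SJ[X_n]_d$ in the space of symmetric elements of degree $d$ is bounded by a polynomial in $d$. That space has dimension $\frac12(n^d+n^{\lceil d/2\rceil})$. Adding $\dim(S_n)_d$ gives the second estimate. ∎
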